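\documentclass[journal]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,cite}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{defn}{Definition}
\newtheorem{prop}{Property}
\newtheorem{rem}{Remark}
\newtheorem{ex}{Example}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\DoF}{DoF}

\begin{document}

\title{Sum Rank Converses for Interference Alignment in Storage and Wireless Networks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Linear interference alignment operates on vectors, and their length determines its cost. We find the growth of this length in the two standard settings. We prove that a linear minimum storage regenerating code with $k$ data nodes and $r$ parity nodes has sub-packetization at least $r^{(k-1)/(2r)}$. The previous bound was $e^{\Omega(k/r)}$, and known codes attain $r^{\lceil k/r\rceil+1}$. We also prove that linear schemes for the $K$-user interference channel with diversity $L$ fall short of $K/2$ degrees of freedom by $\Theta_K(L^{-1/N})$, where $N=K^2-3K+1$. The scheme of Cadambe and Jafar therefore has the optimal exponent for every $K\geq3$. Both converses use an echelon form to show that a lower bound on a sum of ranks is preserved under block diagonal multiplication.
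\end{abstract}

\section{Introduction}

In distributed storage, a file is divided among $k$ nodes and protected by $r$ parity nodes. Each node holds a vector of $\ell$ symbols, where $\ell$ is called the sub-packetization. A Minimum Storage Regenerating (MSR) code tolerates any $r$ failures, and rebuilds a single failed node from only $\ell/r$ symbols of each survivor \cite{dimakis}. This is possible because the contributions of the unwanted nodes are aligned in small subspaces \cite{cjmrs}. Codes are known with $\ell=r^{\lceil k/r\rceil+1}$ \cite{sak,yb}, and with $\ell=r^{\lceil k/(r+1)\rceil}$ if only the data nodes are repaired \cite{wtb}. A recent construction with polynomial sub-packetization appears in \cite{wang}. Lower bounds were developed in \cite{twb,gtc,ag}. The strongest one known to us is $\ell\geq e^{\Omega(k/r)}$, by Alrabiah and Guruswami \cite{ag}, who left open whether the base of the exponent can be raised to $r$. The base $r$ had been obtained when the survivors send uncoded symbols \cite{twb,bk}. The question matters most at a fixed rate, where the constructions have polynomial sub-packetization and the bound of \cite{ag} is a constant.

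Suppose instead that $K$ transmitter-receiver pairs share $L$ parallel wireless channels. Cadambe and Jafar \cite{cj} showed that linear precoding approaches $K/2$ degrees of freedom as $L$ grows. Their scheme leaves a gap of order $L^{-1/N}$, where $N=K^2-3K+1$, and it has remained unclear whether such slow convergence is necessary. Bresler and Tse \cite{bt} proved that it is for $K=3$, where $N=1$. For fixed $K\geq4$, the strongest converse known to us is the bound $\Omega(L^{-1/2})$ of Li and \"Ozg\"ur \cite{lo}. Its exponent does not reflect the number of users.

In this work we answer both questions. We prove that
\begin{equation}\label{eq:main}
\ell\geq r^{(k-1)/(2r)}
\end{equation}
for every linear MSR code over every field. This determines the logarithm of the optimal sub-packetization up to an absolute constant factor. We do not determine that constant. For the interference channel, we prove that the gap is $\Theta_K(L^{-1/N})$ for every $K\geq3$ and every coherence time.

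One step of our method has a counterpart in the streaming codes of Mahmood, Badr, and Khisti \cite{mbk}. They measure a block diagonal channel by a sum of ranks, and they show that super-regularity survives block diagonal multiplication by using an echelon form to sort degrees. We use a similar device to show that an inequality for a sum of ranks survives. We combine it with the spaces of maps studied in \cite{ag} for the storage problem, and with an argument of Petridis \cite{petridis} for the wireless problem.

Section~\ref{sec:problems} defines the two problems, and Section~\ref{sec:background} reviews the prior results. The preservation theorem is proven in Section~\ref{sec:preserve}. It is applied to MSR codes in Section~\ref{sec:msr} and to the interference channel in Section~\ref{sec:ic}. The Appendix contains proofs of the known properties on which we rely.

\section{Alignment Problems}\label{sec:problems}

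\subsection{Storage Model}

Let $\F$ be any field, let $k,r\geq2$, and let $n=k+r$. An $(n,k,\ell)$ \emph{MDS array code} is a subspace $\cC\subseteq(\F^\ell)^n$ whose projection onto any $k$ of the $n$ blocks is a bijection. Node $j$ stores the block $c_j$ of a codeword.

\begin{defn}\label{def:msr}
Node $i$ has \textbf{optimal repair} if there are matrices $B_j\in\F^{(\ell/r)\times\ell}$ and $D_j\in\F^{\ell\times(\ell/r)}$ such that
\begin{equation}\label{eq:repair}
c_i=\sum_{j\neq i}D_jB_jc_j\quad\text{for all }c\in\cC.
\end{equation}
The code is \textbf{MSR} if every node has optimal repair.\footnote{In \cite{mbk} the same letters stand for Maximum Sum Rank. We use them only in the storage sense.}
\end{defn}

Node $j$ sends $B_jc_j$, which meets the cut-set bound of \cite{dimakis}. The matrices may depend on both $i$ and $j$. Since $r$ divides $\ell$, we always have $\ell\geq r$.

\subsection{Channel Model}

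Let $\F$ be $\mathbb{R}$ or $\mathbb{C}$, and let $K\geq3$. There are $L$ parallel channels, each constant over $T$ uses. Transmitter $j$ sends $x_j\in\F^{LT}$, and receiver $i$ observes $\sum_jH_{ij}x_j$ in noise, where
\[
H_{ij}=\diag\big(h_{ij}(1)I_T,\dots,h_{ij}(L)I_T\big).
\]
The $K^2L$ gains have a joint density and are known to all users. The matrices $H_{ij}$ commute with one another.

\begin{defn}
A \textbf{linear scheme} is a tuple of subspaces $V_1,\dots,V_K\subseteq\F^{LT}$ such that
\begin{equation}\label{eq:decode}
H_{ii}V_i\cap\sum_{j\neq i}H_{ij}V_j=\{0\},\quad 1\leq i\leq K.
\end{equation}
We write $\DoF$ for the largest value of $\frac{1}{LT}\sum_j\dim V_j$ over all linear schemes.
\end{defn}

This is the model of \cite{bt,lo}. The subspaces may depend arbitrarily on the gains and may have different dimensions.

\section{Background}\label{sec:background}

\subsection{Degree Ordering and Super-regular Matrices}

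A matrix without zero entries is \emph{super-regular} if all of its square sub-matrices are non-singular. Almeida, Napp, and Pinto \cite{anp} construct such matrices from entries of increasing degree, so that one term of each Leibniz expansion cannot cancel. In \cite{mbk}, the matrix is then multiplied by a block diagonal matrix over the ground field. This product disturbs the degrees inside each block, but keeps the order of the blocks. An echelon form restores the order inside the blocks, after which only leading terms need to be examined. Section~\ref{sec:preserve} uses a similar echelon form, with the block index serving as the degree. The Frobenius powers of \cite{mbk} are not needed.

Super-regularity is also the only property of the wireless channel that we use. Call the channel \emph{super-regular} if all gains are non-zero and the matrix $\big(\mu(h(p))\big)_{p,\mu}$ is super-regular. Here $1\leq p\leq L$, the vector $h(p)$ lists the $K^2$ gains of channel $p$, and $\mu$ runs over all Laurent monomials in $K^2$ variables.

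\begin{prop}\label{prop:sr}
The channel is super-regular with probability one.
\end{prop}

\subsection{MSR Subspace Families}

Subspaces $S_1,\dots,S_\nu\subseteq\F^\ell$ of dimension $\ell/r$ form an $(\ell,r)$ \emph{family} if there are invertible matrices $\Phi_{i,s}$, for $1\leq i\leq\nu$ and $1\leq s\leq r$, such that
\begin{align}
\Phi_{i,s}S_j&=S_j\quad\text{for all }j\neq i,\label{eq:align}\\
\Phi_{i,1}S_i\oplus\dots\oplus\Phi_{i,r}S_i&=\F^\ell.\label{eq:span}
\end{align}

\begin{prop}[Tamo et al.\ \cite{twb}, Goparaju et al.\ \cite{gtc}]\label{prop:family}
If $\nu\leq k-1$ nodes of an $(n,k,\ell)$ MDS array code have optimal repair, then there is an $(\ell,r)$ family of $\nu$ subspaces.
\end{prop}

Alrabiah and Guruswami \cite{ag} consider the space of all matrices that leave $S_1,\dots,S_t$ invariant. They show that its dimension shrinks by a fixed factor at each step, and conclude that
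\begin{equation}\label{eq:ag}
\ell\geq\Big(\frac{r^2}{r^2-r+1}\Big)^{(k-1)/2}.
\end{equation}
Their factor is exact at the first step. We obtain more by imposing the constraints in a random order and showing that the guaranteed rate of decay increases along the way.

\subsection{The Cadambe--Jafar Scheme}\label{sec:cj}

Assume that all gains are non-zero. As in \cite{cj}, we normalize the cross links. Let
\begin{align*}
P_1&=I,& P_2&=H_{32}^{-1}H_{31},& P_j&=H_{2j}^{-1}H_{21}\ \ (j\geq3),\\
Q_1&=H_{12}P_2,& Q_i&=H_{i1}\ \ (i\geq2),
\end{align*}
and let $R_{ij}=Q_i^{-1}H_{ij}P_j$ for $i\neq j$. Then $R_{ij}=I$ on the $2K-1$ links
\begin{equation}\label{eq:tree}
(i,1)\ \ (i\geq2),\quad(2,j)\ \ (j\geq3),\quad(3,2),\quad(1,2).
\end{equation}
These links form a spanning tree on the transmitters and receivers. In this tree, every transmitter is within two links of transmitter $1$, and every receiver is within three.

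The number of remaining cross links is
\[
N=K(K-1)-(2K-1)=K^2-3K+1.
\]
We denote their matrices by $R_1,\dots,R_N$ and let
\[
\cM_m=\{R_1^{e_1}\cdots R_N^{e_N}:0\leq e_1,\dots,e_N<m\}.
\]
Each $R_a$ involves the gain of its own link, which occurs in none of the others. Hence $\cM_m$ is given by $m^N$ distinct Laurent monomials. For a set of matrices $\cM$ and a subspace $X$, we write $\cM X=\sum_{M\in\cM}MX$.

\begin{prop}[Cadambe and Jafar \cite{cj}]\label{prop:cj}
Every super-regular channel satisfies $\DoF\geq\frac K2\big(1-4NL^{-1/N}\big)$.
\end{prop}

\section{Preservation of Sum Rank Inequalities}\label{sec:preserve}

Let $A_{ij}:X_j\to Y_i$ be a finite array of linear maps between finite-dimensional spaces. For a tuple $Z=(Z_j)$ of subspaces $Z_j\subseteq X_j$, we define its \emph{size} and its \emph{sum rank} by
\[
|Z|=\sum_j\dim Z_j,\qquad\sigma(Z)=\sum_i\dim\Big(\sum_jA_{ij}Z_j\Big).
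\]
We use the same notation for tuples of subspaces $Z_j\subseteq X_j^b$. In that case each $A_{ij}$ is replaced by the block diagonal map $\hat A_{ij}=\diag(A_{ij},\dots,A_{ij})$ with $b$ blocks.

\begin{thm}\label{thm:preserve}
Suppose that $\sigma(Z)\geq\kappa|Z|$ for all tuples with $Z_j\subseteq X_j$. Then for every $b\geq1$, the same inequality holds for all tuples with $Z_j\subseteq X_j^b$.
\end{thm}

\begin{IEEEproof}
Define the degree of a block vector $z=(z_1,\dots,z_b)$ as the largest $t$ with $z_t\neq0$, and let $\deg0=0$. For a space $W$ of block vectors, let
\[
W^{(t)}=\{z_t:z\in W,\ \deg z\leq t\}
\]
be its space of leading blocks in degree $t$. On the vectors of $W$ of degree at most $t$, the map $z\mapsto z_t$ has as its kernel the vectors of degree at most $t-1$. Therefore
\begin{equation}\label{eq:echelon}
\dim W=\sum_{t=1}^b\dim W^{(t)}.
\end{equation}
In other words, $W$ has an echelon basis, sorted by degree, whose leading blocks in degree $t$ form a basis of $W^{(t)}$.

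The map $\hat A_{ij}$ does not increase degrees, and it acts on block $t$ as $A_{ij}$. It follows that
\[
\Big(\sum_j\hat A_{ij}Z_j\Big)^{(t)}\supseteq\sum_jA_{ij}Z_j^{(t)}.
\]
Let $Z^{(t)}$ be the tuple $(Z_j^{(t)})$. Summing dimensions over $i$ and $t$, and using \eqref{eq:echelon} twice, gives
\[
\sigma(Z)\geq\sum_t\sigma(Z^{(t)})\geq\kappa\sum_t|Z^{(t)}|=\kappa|Z|.
\]
\end{IEEEproof}

\begin{rem}
We do not claim Theorem~\ref{thm:preserve} as new in itself. In representation theory it corresponds to the fact that direct sums of a semistable representation are semistable \cite{king}. Our contribution is its use in the next two sections. In each of them, the hypothesis is arranged by passing to an extremal subspace.
\end{rem}

\section{Sub-packetization of MSR Codes}\label{sec:msr}

Fix an $(\ell,r)$ family $S_1,\dots,S_\nu$. The \emph{load} of a non-zero subspace $X\subseteq\F^\ell$ is
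\[
w(X)=\frac{1}{\dim X}\sum_{i=1}^\nu\dim(X\cap S_i).
\]

\begin{thm}\label{thm:load}
Every non-zero subspace $X\subseteq\F^\ell$ satisfies
\[
\ell\cdot\dim X\geq r^{w(X)}.
\]
\end{thm}

\subsection{Spaces of Maps}

Replacing $X$ by a non-zero subspace of $X$ with the largest load only strengthens the claim. We may therefore write $w=w(X)$ and assume that
\begin{equation}\label{eq:maxload}
\sum_i\dim(Y\cap S_i)\leq w\dim Y\quad\text{for all }Y\subseteq X.
\end{equation}
Let $E_i=X\cap S_i$. For a space $\cL$ of linear maps defined on $X$, let $\cL|_{E_i}$ be the space of their restrictions to $E_i$.

\begin{lem}\label{lem:cover}
Every subspace $\cL\subseteq\Hom(X,\F^\ell)$ satisfies
\[
\sum_{i=1}^\nu\dim\cL|_{E_i}\geq w\dim\cL.
\]
\end{lem}

\begin{IEEEproof}
Consider first a space of functionals $Z\subseteq X^*$, with common kernel $Y\subseteq X$. The common kernel of $Z|_{E_i}$ is $Y\cap S_i$, so $\dim Z|_{E_i}=\dim E_i-\dim(Y\cap S_i)$. By \eqref{eq:maxload},
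\[
\sum_i\dim Z|_{E_i}\geq w\dim X-w\dim Y=w\dim Z.
\]
This is the hypothesis of Theorem~\ref{thm:preserve} for the single space $X^*$ and the restriction maps $X^*\to E_i^*$. An element of $\Hom(X,\F^\ell)$ is a list of $\ell$ functionals, and restriction acts on this list block diagonally. The lemma is thus the case $b=\ell$ of the theorem.
\end{IEEEproof}

For $J\subseteq\{1,\dots,\nu\}$, define
\[
\cL_J=\{\phi\in\Hom(X,\F^\ell):\phi(E_j)\subseteq S_j\text{ for all }j\in J\},
\]
and let $\rho_i(J)=\dim\cL_J|_{E_i}$. When $X=\F^\ell$, these are the spaces of \cite{ag}, and the next lemma adapts one step of that work.

\begin{lem}\label{lem:cut}
Let $i\notin J$ and $J'=J\cup\{i\}$. Then
\begin{align}
\dim\cL_J-\dim\cL_{J'}&=\rho_i(J)-\rho_i(J'),\label{eq:drop}\\
\rho_i(J)&\geq r\,\rho_i(J').\label{eq:cut}
\end{align}
\end{lem}

\begin{IEEEproof}
A map in $\cL_J$ that vanishes on $E_i$ belongs to $\cL_{J'}$. Restriction to $E_i$ therefore has the same kernel on $\cL_J$ and on $\cL_{J'}$, which proves \eqref{eq:drop}.

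By \eqref{eq:align}, we have $\Phi_{i,s}\cL_{J'}\subseteq\cL_J$ for every $s$. The restriction of $\Phi_{i,s}\cL_{J'}$ to $E_i$ has dimension $\rho_i(J')$, because $\Phi_{i,s}$ is invertible. Its members take values in $\Phi_{i,s}S_i$. By \eqref{eq:span}, these $r$ subspaces of $\cL_J|_{E_i}$ form a direct sum, which proves \eqref{eq:cut}.
\end{IEEEproof}

\subsection{Proof of Theorem~\ref{thm:load}}

Lemma~\ref{lem:cover} says that the restrictions of $\cL_J$ are large in total. Lemma~\ref{lem:cut} says that imposing a constraint makes the corresponding restriction small. The total must then be carried mainly by the constraints that remain, and these become more costly as fewer of them are left.

\begin{IEEEproof}[Proof of Theorem~\ref{thm:load}]
For $0\leq p\leq1$, let $J$ contain each index independently with probability $p$. Define the polynomials
\begin{align*}
f(p)&=\mathbb{E}\dim\cL_J,\\
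a_i(p)&=\mathbb{E}\,\rho_i(J\setminus\{i\}),\qquad b_i(p)=\mathbb{E}\,\rho_i(J\cup\{i\}).
\end{align*}
We have $f(0)=\ell\dim X$. The inclusion map of $X$ lies in every $\cL_J$, so $f(p)\geq1$ on $[0,1]$.

The expectation is affine in the probability of each single index. The chain rule, as in the Margulis--Russo formula \cite{russo}, together with \eqref{eq:drop} gives
\begin{equation}\label{eq:derivative}
-f'(p)=\sum_i(a_i-b_i).
\end{equation}
By \eqref{eq:cut}, we have $b_i\leq(a_i-b_i)/(r-1)$. Applying Lemma~\ref{lem:cover} to $\cL_J$ and taking expectations,
\begin{align*}
wf(p)&\leq\sum_i\big((1-p)a_i+pb_i\big)\\
&=\sum_i\big((1-p)(a_i-b_i)+b_i\big)\\
&\leq-\Big(1-p+\frac1{r-1}\Big)f'(p),
\end{align*}
where the last step uses \eqref{eq:derivative}. Integration yields
\[
\ln\frac{f(0)}{f(1)}\geq w\int_0^1\frac{dp}{1-p+\frac1{r-1}}=w\ln r.
\]
Since $f(1)\geq1$, we conclude that $\ell\dim X\geq r^w$.
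\end{IEEEproof}

\subsection{The Bound for Codes}

\begin{thm}\label{thm:msr}
If at least $k-1$ nodes of an $(n,k,\ell)$ MDS array code have optimal repair, then $\ell\geq r^{(k-1)/(2r)}$. Consequently, the least sub-packetization $\ell^*$ of a linear MSR code, over all fields, satisfies
\[
\log\ell^*=\Theta\Big(\frac nr\log r\Big)
\]
uniformly for $k,r\geq2$.
\end{thm}

\begin{IEEEproof}
Property~\ref{prop:family} gives a family with $\nu=k-1$. The whole space has load $(k-1)/r$, so Theorem~\ref{thm:load} gives $\ell^2\geq r^{(k-1)/r}$.

Ye and Barg \cite{yb} construct MSR codes with $\ell=r^{\lceil n/r\rceil}$ over sufficiently large finite fields. Together with $\ell\geq r$, this shows that
\[
\max\Big\{1,\frac{k-1}{2r}\Big\}\leq\log_r\ell^*\leq\Big\lceil\frac nr\Big\rceil.
\]
Both sides are $\Theta(n/r)$.
\end{IEEEproof}

At a fixed rate $R=k/n$, the theorem gives $\ell=\Omega_R\big(n^{R/(2(1-R))}\big)$. The degree of any polynomial bound on the sub-packetization must therefore grow like $1/(1-R)$ as $R\to1$, as it does in the known constructions.

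\begin{rem}
Suppose that repair uses any $d$ of the survivors, where $k<d<n-1$, and that each sends $\ell/(d-k+1)$ symbols. Retaining only $d+1$ nodes shows that \eqref{eq:main} holds with $d-k+1$ in place of $r$.
\end{rem}

\begin{rem}
If the $S_i$ are coordinate subspaces, then some coordinate axis has load at least $\nu/r$. Taking this axis as $X$ gives $\ell\geq r^{\nu/r}$. Theorem~\ref{thm:load} thus also contains the bound of \cite{twb} for uncoded repair.
\end{rem}

\subsection{Example and Numerical Comparison}

\begin{ex}
Let $S_1,\dots,S_r$ be the coordinate axes of $\F^r$, and let $X=S_1$. Then $w=1$ and $f(p)=r-(r-1)p$, and the differential inequality in the proof is an equality for every $p$. Next let $r=2$, and take three distinct lines in $\mathbb{R}^2$. The largest load is $3/2$, and it is attained only by $X=\mathbb{R}^2$. Since $\ell=2<2^{3/2}$, the factor $\dim X$ cannot be omitted from Theorem~\ref{thm:load}.
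\end{ex}

Table~\ref{tab:compare} compares the bounds at rates close to $8/9$. The bound \eqref{eq:ag} stays below $e^4$ along this sequence, while ours equals $r^4$.

\begin{table}[h]
\centering
\begin{tabular}{c|c|c|c}
$(k,r)$ & Bound \eqref{eq:ag} & Theorem~\ref{thm:msr} & Achieved in \cite{wtb}\\ \hline\hline
$(17,2)$ & $10$ & $2^4$ & $2^6$\\
$(33,4)$ & $28$ & $4^4$ & $4^7$\\
$(81,10)$ & $44$ & $10^4$ & $10^8$\\
$(801,100)$ & $54$ & $100^4$ & $100^8$
\end{tabular}
\caption{Sub-packetization for optimal repair of the data nodes when $k=8r+1$.}
\label{tab:compare}
\end{table}

\section{Diversity of the Interference Channel}\label{sec:ic}

\begin{thm}\label{thm:ic}
Let $K\geq3$, $N=K^2-3K+1$, and $L,T\geq1$. Every super-regular channel satisfies
\[
\DoF\leq\frac K2\Big(1-\frac{1}{43KN\,L^{1/N}}\Big).
\]
\end{thm}

With Properties~\ref{prop:sr} and~\ref{prop:cj}, this shows that $K/2-\DoF=\Theta_K(L^{-1/N})$ with probability one.

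Li and \"Ozg\"ur \cite{lo} observed that a good scheme is nearly invariant under each $R_a$, although decoding prevents it from being nearly invariant under all diagonal matrices. We begin from the same observation. The new step is to find a sub-scheme whose alignment does not deteriorate when it is multiplied by all $N$ matrices, any number of times.

In this section we use Section~\ref{sec:preserve} with $A_{ij}=H_{ij}$ for $i\neq j$ and $A_{ii}=0$. For a tuple $Y=(Y_1,\dots,Y_K)$ of subspaces of $\F^{LT}$, this means that
\[
\sigma(Y)=\sum_i\dim U_i(Y),\quad\text{where }U_i(Y)=\sum_{j\neq i}H_{ij}Y_j.
\]
Fix a non-zero linear scheme $V$. Among the non-zero tuples $X$ with $X_j\subseteq V_j$, choose one that minimizes
\[
\kappa=\sigma(X)/|X|.
\]
Then $X$ also satisfies \eqref{eq:decode}. For $V$, condition \eqref{eq:decode} gives $|V|+\sigma(V)\leq KLT$. Since $\sigma(V)\geq\kappa|V|$, we have
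\begin{equation}\label{eq:dofkappa}
\frac{|V|}{LT}\leq\frac{K}{1+\kappa}.
\end{equation}
It remains to bound $\kappa$ from below.

\subsection{Preservation of Alignment after Multiplication}

The following lemma is a version, for tuples of subspaces, of the sumset lemma of Petridis \cite{petridis}. A version for division rings is due to Lecouvey \cite{lecouvey}. We write $\cM X$ for the tuple $(\cM X_j)$.

\begin{lem}\label{lem:petridis}
Let $\cM=\{M_1,\dots,M_b\}$ be a set of matrices that commute with every $H_{ij}$. Then $\sigma(\cM X)\leq\kappa|\cM X|$.
\end{lem}

\begin{IEEEproof}
Define $\psi(z_1,\dots,z_b)=\sum_tM_tz_t$, and let $Z_j=X_j^b\cap\ker\psi$. Since $\cM X_j=\psi(X_j^b)$, we have
\[
|\cM X|=b|X|-|Z|.
\]
Commutativity gives $\psi\hat H_{ij}=H_{ij}\psi$. Hence $U_i(\cM X)=\psi\big(U_i(X)^b\big)$, and the subspace $\sum_{j\neq i}\hat H_{ij}Z_j$ of $U_i(X)^b$ lies in $\ker\psi$. It follows that
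\[
\sigma(\cM X)\leq b\,\sigma(X)-\sigma(Z).
\]
By the minimality of $\kappa$, the spaces $X_j$ satisfy the hypothesis of Theorem~\ref{thm:preserve}. Thus $\sigma(Z)\geq\kappa|Z|$, and the right side is at most $\kappa(b|X|-|Z|)$.
\end{IEEEproof}

\subsection{Growth of an Aligned Tuple}

\begin{lem}\label{lem:step}
For any tuple $Y$, the number $\Delta=\sigma(Y)-|Y|$ is non-negative. Moreover, for $1\leq a\leq N$,
\[
\sum_j\dim(Y_j+R_aY_j)\leq|Y|+5K\Delta.
\]
\end{lem}

\begin{IEEEproof}
For $i\neq j$, let $\delta_{ij}=\dim U_i(Y)-\dim Y_j\geq0$. For each $s\not\equiv0$ modulo $K$, we have $\sum_j\delta_{j+s,j}=\Delta$, with indices read modulo $K$. Hence $0\leq\delta_{ij}\leq\Delta$.

We use the subspace metric $\dist(A,B)=\dim(A+B)-\dim(A\cap B)$ \cite{kk}, which is invariant under invertible maps. Let $\tilde Y_j=P_j^{-1}Y_j$ and $\tilde U_i=Q_i^{-1}U_i(Y)$. Since $H_{ij}Y_j\subseteq U_i(Y)$,
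\begin{equation}\label{eq:link}
\dist(R_{ij}\tilde Y_j,\tilde U_i)=\delta_{ij}\leq\Delta\quad\text{for }i\neq j.
\end{equation}
On the tree \eqref{eq:tree} we have $R_{ij}=I$. The triangle inequality along its paths gives
\[
\dist(\tilde Y_t,\tilde Y_j)\leq4\Delta,\qquad\dist(\tilde U_i,\tilde Y_t)\leq5\Delta
\]
for all $i,j,t$. Now write $R_a=R_{ij}$, and pass from $R_a\tilde Y_t$ through $R_a\tilde Y_j$ and $\tilde U_i$ to $\tilde Y_t$. With \eqref{eq:link}, this gives $\dist(R_a\tilde Y_t,\tilde Y_t)\leq10\Delta$.

The same bound holds for $Y_t$, because $P_t$ commutes with $R_a$. The spaces $Y_t$ and $R_aY_t$ have equal dimensions, so $\dim(Y_t+R_aY_t)\leq\dim Y_t+5\Delta$. Summing over $t$ completes the proof.
\end{IEEEproof}

In particular, $\kappa\geq1$. We next show that the tuple must eventually grow by a constant factor if $\kappa$ is close to $1$.

\begin{lem}\label{lem:closure}
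If $m^N\geq L$, then
\[
|\cM_mX|\geq\frac{K-1}{K}\cdot\frac{1+\kappa}{\kappa}\,|X|.
\]
\end{lem}

\begin{IEEEproof}
By super-regularity, $\cM_m$ spans the algebra of all matrices $\diag(c_1I_T,\dots,c_LI_T)$. Let $\bar X=\cM_mX$. Each $\bar X_j$ is then invariant under every channel matrix, and so $U_i(\bar X)=\sum_{j\neq i}\bar X_j$.

The space $W=\sum_j\bar X_j$ contains both $H_{ii}X_i$ and $U_i(X)$, which intersect trivially by \eqref{eq:decode}. Summing over $i$ gives
\[
K\dim W\geq|X|+\sigma(X)=(1+\kappa)|X|.
\]
Choose a basis of $W$ from the union of the $\bar X_j$. Each basis vector lies in $U_i(\bar X)$ for at least $K-1$ values of $i$. With Lemma~\ref{lem:petridis}, we obtain
\[
\kappa|\bar X|\geq\sigma(\bar X)\geq(K-1)\dim W.
\]
The last two displays imply the lemma.
\end{IEEEproof}

\subsection{Proof of Theorem~\ref{thm:ic}}

\begin{IEEEproof}[Proof of Theorem~\ref{thm:ic}]
Let $m=\lceil L^{1/N}\rceil$ and $\Lambda=KNL^{1/N}$. Starting from $\{I\}$, we reach $\cM_m$ in $N(m-1)$ steps of the form $\cM\mapsto\cM\cup R_a\cM$. Before each step, Lemma~\ref{lem:petridis} shows that $Y=\cM X$ has $\Delta\leq(\kappa-1)|Y|$. By Lemma~\ref{lem:step}, the step multiplies the size by at most $1+5K(\kappa-1)$. Therefore
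\[
\frac{|\cM_mX|}{|X|}\leq\big(1+5K(\kappa-1)\big)^{N(m-1)}\leq e^{5\Lambda(\kappa-1)}.
\]
Since $K\geq3$ and $\kappa\geq1$, Lemma~\ref{lem:closure} bounds the same ratio from below by
\[
\frac{4}{3\kappa}\geq\frac43\,e^{-(\kappa-1)}.
\]
Hence $\ln(4/3)\leq6\Lambda(\kappa-1)$, and so $\kappa\geq1+1/(21\Lambda)$. Substituting in \eqref{eq:dofkappa},
\[
\frac{|V|}{LT}\leq\frac K2\Big(1-\frac1{42\Lambda+1}\Big)\leq\frac K2\Big(1-\frac1{43\Lambda}\Big).
\]
\end{IEEEproof}

To achieve $(1-\epsilon)K/2$ degrees of freedom, the diversity $L\geq(43KN\epsilon)^{-N}$ is thus necessary, and $L\geq(4N/\epsilon)^N$ is sufficient. For four and five users, the required diversity has order $\epsilon^{-5}$ and $\epsilon^{-11}$ respectively. The previous converse gave $\epsilon^{-2}$ in both cases.

\begin{rem}
The theorem also applies when there are many users. Suppose that $2\leq L\leq2^N$, and let $K'\geq3$ be the least integer with $N'=K'^2-3K'+1\geq\log_2L$. The $K'$ users with the largest subspaces form a scheme for a super-regular channel. Since $L^{1/N'}\leq2$, Theorem~\ref{thm:ic} gives $\DoF\leq\frac K2\big(1-\Omega((\log L)^{-3/2})\big)$ with an absolute constant. In this range, the relative gap proven in \cite{lo} is $\Omega(L^{-1/4})$.
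\end{rem}

\section{Conclusion}

We give two converses for linear interference alignment, both based on the preservation of a sum rank inequality under block diagonal multiplication. The optimal sub-packetization of linear MSR codes is $r^{\Theta(n/r)}$. The diversity that brings $K$ users within a fraction $\epsilon$ of $K/2$ degrees of freedom is $\Theta_K(\epsilon^{-(K^2-3K+1)})$.

The leading constants remain open. We prove that an $(\ell,r)$ family has at most $2r\log_r\ell$ members, while the construction of \cite{wtb} has $(r+1)\log_r\ell$. The conjecture that the latter value is exact (see \cite{ag}) is not settled here. For the interference channel, our bounds on the gap differ by a factor polynomial in $K$. Non-linear schemes are outside the scope of both results.

\appendices

\section{Proofs of the Background Properties}

\subsection{Proof of Property~\ref{prop:sr}}

Regard the gains as variables. Different rows of a square sub-matrix involve disjoint sets of variables, and the entries of one row are distinct monomials. The terms of the Leibniz formula are therefore distinct monomials, and the determinant is a non-zero Laurent polynomial. Its zero set has measure zero, and there are only countably many such sub-matrices.

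\subsection{Proof of Property~\ref{prop:family}}

Assume that nodes $1,\dots,\nu$ have optimal repair. Let $\pi_j$ be the projection of the dual code $\cC^\perp$ onto block $j$. A dual codeword that vanishes on $r$ blocks is zero, because $\cC$ takes arbitrary values on the other $k$. As $\dim\cC^\perp=r\ell$, the map $(\pi_{k+1},\dots,\pi_{k+r})$ is a bijection. We can thus write
\[
\pi_j=\sum_{s=1}^rC_{j,s}\pi_{k+s},\quad1\leq j\leq k.
\]
Each $C_{j,s}$ is invertible, since a non-zero vector in its kernel would give a non-zero dual codeword vanishing on $r$ blocks.

Fix $i\leq\nu$. The rows of \eqref{eq:repair} span an $\ell$-dimensional space $W_i\subseteq\cC^\perp$ with $\pi_iW_i=\F^\ell$ and $\dim\pi_jW_i\leq\ell/r$ for $j\neq i$. It embeds in the product of the spaces $\pi_{k+s}W_i$. By counting dimensions, it equals this product, and each factor has dimension $\ell/r$. Consequently,
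\[
\pi_jW_i=\sum_sC_{j,s}\pi_{k+s}W_i,\quad1\leq j\leq k.
\]
For $j\neq i$, every summand must equal $\pi_jW_i$. For $j=i$, the sum is direct and equals $\F^\ell$.

Let $S_i=\pi_kW_i$ and $G_{j,s}=C_{j,s}C_{k,s}^{-1}$. The case $j=k$ shows that $\pi_{k+s}W_i=C_{k,s}^{-1}S_i$, so the summands above are the spaces $G_{j,s}S_i$. The matrices $\Phi_{j,s}=G_{j,1}^{-1}G_{j,s}$ then satisfy \eqref{eq:align} and \eqref{eq:span}.

\subsection{Proof of Property~\ref{prop:cj}}

A scheme for $T=1$ can be repeated $T$ times, so let $T=1$. We may assume that $L^{1/N}>4N$. Let $u=(L/2)^{1/N}$ and $m=\lfloor u\rfloor-1\geq1$. Let $E$ be the line spanned by the all-one vector, and take $V_j=P_j\cM_mE$.

The interference at receiver $i$ lies in $Q_i\cM_{m+1}E$, and the desired signal is $H_{ii}P_i\cM_mE$. These spaces are spanned by the evaluations of $(m+1)^N+m^N\leq L$ monomials. The monomials are distinct, since only those of the desired signal contain $h_{ii}$. By super-regularity, their evaluations are linearly independent. Hence \eqref{eq:decode} holds, and
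\[
\DoF\geq\frac{Km^N}{L}\geq\frac K2\Big(1-\frac2u\Big)^N\geq\frac K2\big(1-4NL^{-1/N}\big).
\]

\end{document}
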